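# The solutions of the multivariate smoothing equation with irreducible matrix weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all solutions of $X\overset{d}{=}\sum_{j\le N}T_jX_j$ in $\mathbb R^d$ when the random matrices $T_j$ have no common invariant subspace. The matrices may be singular and have entries of either sign. No density, proximality, non-lattice or $L\log L$ condition is needed, and the critical case and the index $\alpha=1$ are included. Up to a martingale shift, the solutions correspond bijectively to the Lévy exponents of order $\alpha$ that solve the linearized equation. The same proof determines all nonnegative solutions for nonnegative matrices.

## 1. Introduction and results

### 1.1 The problem

Let $(T_1,\dots,T_N)$ be random real $d\times d$ matrices, with $0\le N<\infty$ almost surely. We study

$$X\overset{d}{=}\sum_{j=1}^N T_jX_j, \tag{1.1}$$

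where the $X_j$ are independent copies of $X$, independent of the weights.

Attach an independent copy $(T_j(v))_j$ of the weights to each vertex $v$ of the resulting Galton–Watson tree. Put $L(\varnothing)=\mathrm{Id}$, $L(vj)=L(v)T_j(v)$, and

$$m(s)=\lim_{n\to\infty}\Big(\mathbb E\sum_{|v|=n}\|L(v)\|^s\Big)^{1/n}.$$

This function is log-convex. Its first crossing of $1$ is the index $\alpha$. The case $m'(\alpha-)=0$ is called *critical*.

Mentemeier [Me] describes the characterization of all solutions for general matrices as the long-term goal of the subject. The best previous results that I know are the following.

- **Scalars.** Nonnegative weights are treated in [DL, Li, BK, ABM, AM], and real weights by Iksanov and Meiners [IM]. For mixed signs and $\alpha=1$, [IM] assumes spread-out weights and excludes the critical case.
- **Similarities, including complex weights.** Meiners and Mentemeier [MM] solve the non-critical case under an $L\log L$ condition, with spread-out assumptions if $\alpha=1$.
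- **Nonnegative matrices and nonnegative solutions.** The non-critical case is due to Mentemeier [Me] and the critical case to Kolesko and Mentemeier [KM]. Both assume non-lattice weights without zero rows or columns, some product of which is strictly positive. In addition, [KM] assumes $|T_j^\top x|\ge c|x|$ on the orthant. It identifies the logarithmic correction only for weights with a density component or with finitely many values of rank one. Grama, Mentemeier and Xiao [GMX] prove convergence of the derivative martingale for positive matrices with uniformly comparable entries.
- **Other real matrices.** Bassetti and Matthes [BM] treat $\alpha=2$ under regularity assumptions. I know of no classification for $\alpha<2$, critical or not.

### 1.2 Setting

We treat two settings at once.

| State space $\mathbb K$ | Weights | *Transform* of $X$, for $x\in\mathbb K$ | $\kappa$ |
|---|---|---|---|
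| $\mathbb R^d$ | real entries | $\mathbb Ee^{i\langle x,X\rangle}$ | $2$ |
| $[0,\infty)^d$ | nonnegative entries | $\mathbb Ee^{-\langle x,X\rangle}$ | $1$ |

Write $x_v=L(v)^\top x$, so that $x_j=T_j^\top x$, and define

$$\mathcal S\phi(x)=\mathbb E\prod_j\phi(x_j),\qquad Pf(x)=\mathbb E\sum_jf(x_j).$$

A *solution* is a transform $\phi$ with $\mathcal S\phi=\phi$. An *exponent* is a continuous $\Psi:\mathbb K\to\mathbb C$ with $\Psi(0)=0$ such that $e^{-t\Psi}$ is a transform for every $t>0$.

Let $\Gamma$ be the semigroup with identity generated by the support of $\mathbb E\sum_j\delta_{T_j^\top}$. Our standing assumptions are:

**(I)** For all nonzero $x,y\in\mathbb K$ there is $g\in\Gamma$ with $\langle gx,y\rangle\ne0$.

**(A)** There are $0<\theta<\alpha$ such that $\mathbb E\sum_j(\|T_j\|^\theta+\|T_j\|^\alpha)<\infty$, $m(\alpha)=1$, and $m>1$ on $[\theta,\alpha)$.

On $\mathbb R^d$, (I) says that the weights have no nontrivial common invariant subspace. On the orthant it is irreducibility in the sense of Perron and Frobenius. The moment of order $\theta$ follows from that of order $\alpha$ if $\mathbb EN<\infty$.

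The solutions will be parametrized by

$$\mathcal H=\{\Psi\text{ an exponent}:\ P\Psi=\Psi,\ \sup_{x\neq0}|\Psi(x)|/|x|^\alpha<\infty\}$$

and by the vector space $\mathcal E$ of those $w\in\mathbb R^d$ for which $\sum_{|v|=n}L(v)w$ is a uniformly integrable martingale. We denote the limit of this martingale by $Z^w$.

### 1.3 Results

**Theorem 1 (classification).** *If $\alpha>\kappa$, every solution is the transform of a point mass. If $\alpha\le\kappa$, then $\mathcal H\ne\{0\}$, and there is a nonincreasing $\ell:(0,\infty)\to(0,\infty)$, slowly varying at $0$, with the following properties.*

*(a) For every $\Psi\in\mathcal H$, the functions*
$$W_n^\Psi(x)=\sum_{|v|=n}\ell(\|L(v)\|)\,\Psi(x_v)$$
*converge almost surely, locally uniformly in $x$, to a random exponent $W^\Psi$. The function $\phi^\Psi=\mathbb Ee^{-W^\Psi}$ is a solution, and*
$$1-\phi^\Psi(x)=\ell(|x|)\big(\Psi(x)+o(|x|^\alpha)\big)\qquad(x\to0).$$

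*(b) If $\alpha\le1$, then $\Psi\mapsto\phi^\Psi$ is a bijection from $\mathcal H$ onto the set of all solutions.*

*(c) If $1<\alpha\le2$ and $\mathbb K=\mathbb R^d$, then $(w,\Psi)\mapsto\mathbb E\exp\big(i\langle\cdot,Z^w\rangle-W^\Psi\big)$ is a bijection from $\mathcal E\times\mathcal H$ onto the set of all solutions.*

Thus the solutions are the laws of $Z^w+Y$, where, given the weights, $Y$ is infinitely divisible with exponent $W^\Psi$. Here $Z^w=0$ if $\alpha\le1$. In the remaining theorems we assume $\alpha\le\kappa$.

A matrix $g$ is *proximal* if it has an algebraically simple eigenvalue $\lambda_g\neq0$ of larger modulus than all the others.

**Theorem 2 (the generic case).** *Suppose that the numbers $\log|\lambda_g|$, for proximal $g\in\Gamma$, generate a dense subgroup of $\mathbb R$. Then there is a probability measure $\sigma$ on the unit sphere of $\mathbb K$ such that:*

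*(a) If $\mathbb K=\mathbb R^d$ and the weights preserve a closed convex cone other than $\{0\}$ and $\mathbb R^d$, then $\mathcal H$ consists of the functions $\int\psi(\langle x,y\rangle)\,\sigma(dy)$, where $\psi$ is the exponent of a strictly $\alpha$-stable law on $\mathbb R$, possibly degenerate.*

*(b) In all other cases, $\mathcal H$ consists of the nonnegative multiples of $\int|\langle x,y\rangle|^\alpha\,\sigma(dy)$.*

The hypothesis holds whenever $d\ge2$ and $\Gamma\subset GL_d(\mathbb R)$ is strongly irreducible and contains a proximal matrix; see [GL, Section 1]. So for generic weights the solutions form, up to the shift, a family with one or two parameters.

**Theorem 3 (the function $\ell$).** *Suppose that $\mathbb E\big(\sum_j\|T_j\|^{s_0}\big)^{\alpha/s_0}<\infty$ for some $s_0\in(0,\alpha)$. This is automatic if $N$ is bounded.*

*(a) If $m'(\alpha-)<0$, then $\ell(0+)<\infty$.*

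*(b) If $m'(\alpha-)=0$ and $\mathbb E\sum_j\|T_j\|^p<\infty$ for some $p>\alpha$, then $\ell(r)\sim c\log(1/r)$ as $r\to0$, with $c>0$.*

**Theorem 4 (complements).**

*(a) Shifts. If $1<\alpha<2$ and $\mathbb E\|\sum_jT_j\|^p<\infty$ for some $p>\alpha$, then $\mathcal E=\ker(\mathbb E\sum_jT_j-\mathrm{Id})$.*

*(b) The inhomogeneous equation. Let $Q\in\mathbb K$ be random, possibly dependent on the weights. If $\sum_{|v|<n}L(v)Q(v)$ converges in probability to $Z^*$, then the solutions of $X\overset d=\sum_jT_jX_j+Q$ are exactly the laws of $Z^*+Z^w+Y$. The series converges if $\mathbb E|Q|^p<\infty$ for some $p>\alpha$ and either $\alpha<1$, or $\alpha<2$ and $\mathbb EQ=0$.*

*(c) Tails. If $\alpha<\kappa$ and $\Psi$ is positively homogeneous, then $t^\alpha\,\mathbb P((Z^w+Y)/t\in\cdot)/\ell(1/t)$ converges, as $t\to\infty$, to the Lévy measure of $\Psi$ on continuity sets bounded away from $0$.*

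*(d) Similarities. If $\mathbb K=\mathbb R^d$ and the weights are multiples of orthogonal matrices, Theorems 1 and 3 hold without (I). In this case $\mathcal H$ consists of the exponents with $\Psi(gx)=\|g\|^\alpha\Psi(x)$ for all $g\in\Gamma$.*

Besides covering general irreducible matrices, these results remove the lower-bound and density hypotheses of [KM]. They extend [MM] to the critical case, and they remove the spread-out hypotheses of [IM, MM] at $\alpha=1$.

We do not treat reducible weights other than similarities. Nor do we treat the case where $m(s)=\infty$ for all $s<\alpha$, which [ABM, IM, MM] allow under an $L\log L$ condition.

### 1.4 Method

Rescaling a solution to obtain a harmonic function goes back to [DL]. Multiplicative martingales and stopping lines are used as in [BK, ABM, AM], and the eigenfunctions in Lemma 2.1 are those of [Ke, GL].

The obstacle noted in [KM] is the lack of a renewal theory for driftless Markov random walks. We replace it by an elementary overshoot estimate, Lemma 2.2, which uses only $m(s)>1$ for $s<\alpha$. This yields a Liouville theorem on minimal invariant cones, which transfers to the nonlinear equation.

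## 2. The linear equation

Let $\mathbb S$ be the unit sphere of $\mathbb K$. Let $\mathcal F_n$ be generated by the weights attached to generations $<n$, and let $[\cdot]_v$ denote evaluation on the subtree rooted at $v$. *Harmonic* means $Pf=f$. *Homogeneous* means positively homogeneous, of degree $\alpha$ unless stated otherwise. Put $\tau_\lambda f(x)=\lambda^{-\alpha}f(\lambda x)$. Spaces of continuous functions carry the topology of locally uniform convergence. Terms that are undefined because a vector or matrix vanishes are omitted from sums.

We use three standard facts.

**Exponents.** They form a closed convex cone, have nonnegative real part, and include $1-\phi$ for every transform $\phi$. They are Hermitian on $\mathbb R^d$ and increasing on the orthant. The Lévy–Khintchine formula gives
$$|\Psi(x+y)-\Psi(x)-\Psi(y)|\le2|\Psi(x)\Psi(y)|^{1/2}.$$
Hence $|\Psi|^{1/2}$ is subadditive, and a family of exponents dominated by a continuous function vanishing at $0$ is relatively compact.

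**Martingales.** For a solution $\phi$, the product $\Phi_n(x)=\prod_{|v|=n}\phi(x_v)$ is a bounded martingale. Its limit satisfies $\mathbb E\Phi=\phi$ and
$$\Phi(x)=\prod_j[\Phi]_j(x_j)\quad\text{a.s.}\tag{2.1}$$
Conversely, suppose a function $\Phi$ of the tree satisfies $|\Phi|\le1$ and (2.1). Then $\phi=\mathbb E\Phi$ satisfies $\mathcal S\phi=\phi$, and $\Phi_n=\mathbb E[\Phi\mid\mathcal F_n]\to\Phi$.

**Zero sets.** If $f\ge0$ is lower semicontinuous and $Pf\le Cf$, then $\{f=0\}$ is $\Gamma$-invariant.

### 2.1 Eigenfunctions

**Lemma 2.1.** *Let $s>0$ and $\mathbb E\sum_j\|T_j\|^s<\infty$. There is a probability measure $\sigma_s$ on $\mathbb S$ such that*
$$\int\mathbb E\sum_jf(T_jy)\,\sigma_s(dy)=m(s)\int f\,d\sigma_s\tag{2.2}$$
*for all continuous $s$-homogeneous $f$. The function $H_s(x)=\int|\langle x,y\rangle|^s\sigma_s(dy)$ satisfies $PH_s=m(s)H_s$ and $c|x|^s\le H_s(x)\le|x|^s$.*

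*Proof.* For a probability measure $\sigma$ in place of $\sigma_s$, the left side of (2.2) defines a finite measure $\sigma'$ on $\mathbb S$. By the Schauder–Tychonoff theorem, $\sigma\mapsto(\sigma+\sigma')/(1+\sigma'(\mathbb S))$ has a fixed point $\sigma_s$. Then $\sigma_s'=\lambda\sigma_s$ for some $\lambda\ge0$, so $PH_s=\lambda H_s$.

The zero set of $H_s$ is $\Gamma$-invariant and orthogonal to the support of $\sigma_s$. By (I) it is $\{0\}$. Hence $\mathbb E\sum_{|v|=n}|x_v|^s\asymp\lambda^n|x|^s$, and $\lambda=m(s)$. ∎

By convexity, $m(s)\to1$ as $s\uparrow\alpha$. Fix $s_k\uparrow\alpha$ such that $\sigma_{s_k}$ converges to some $\sigma$. Then $\sigma$ satisfies (2.2) with $s=\alpha$. Put
$$H(x)=\int|\langle x,y\rangle|^\alpha\sigma(dy),\qquad\rho=H^{1/\alpha}.$$
As in the lemma, $PH=H$ and $c|x|\le\rho(x)\le|x|$. If $\alpha\le\kappa$, then $H\in\mathcal H$.

### 2.2 Stopping lines

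Fix $x\in\mathbb K$ and a Borel set $D\subset\mathbb K$. Let $J_0=\{\varnothing\}$. Obtain $J_{n+1}$ from $J_n$ by replacing each $v$ with $x_v\in D$ by its children. For a solution $\phi$ with values in $[0,1]$, define
$$P_\phi f(y)=\mathbb E\sum_jf(y_j)\prod_{k\ne j}\phi(y_k),\qquad\mu_n(f)=\mathbb E\sum_{v\in J_n}f(x_v)\prod_{v'\in J_n\setminus\{v\}}\phi(x_{v'}).$$
Conditioning on $\mathcal F_n$ and using $\mathcal S\phi=\phi$ gives
$$\mu_{n+1}(f)=\mu_n(1_DP_\phi f+1_{D^c}f).\tag{2.3}$$
The choice $\phi\equiv1$ gives $P_\phi=P$.

**Lemma 2.2 (overshoot).** *Let $\theta<s<\alpha$ and $\delta>0$. There is $\eta\in(0,1)$ such that, whenever $x\in D\subset\{|y|>r\}$ and $P_\phi H_s\ge(1+\delta)H_s$ on $D$,*
$$\delta\sum_{k<n}\mu_k(H_s1_D)\le\mu_n(H_s)\le2\mu_n(H_s1_{\{|y|>\eta r\}}).$$

*Proof.* The first inequality follows from (2.3). The function $f=H_s1_{\{|y|\le\eta r\}}$ vanishes on $D$, and for $y\in D$,
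$$P_\phi f(y)\le(\eta r)^{s-\theta}\,\mathbb E\sum_j|y_j|^\theta\le C\eta^{s-\theta}H_s(y).$$
By (2.3) and the first inequality, $\mu_n(f)\le C\eta^{s-\theta}\delta^{-1}\mu_n(H_s)$. Since $\mu_n(H_s)<\infty$, it suffices to make this coefficient at most $1/2$. ∎

Let $I_r=I_r(x)$ be the set of vertices $v$ that are the first on their ancestral line to satisfy $\rho(x_v)\le r$.

**Lemma 2.3.** *Take $\phi\equiv1$ and $x\in D=\{\rho>r\}$. Then*
$$\mathbb E\sum_{v\in I_r}|x_v|^s\le C_sr^{s-\alpha}H(x)\quad(\theta<s<\alpha),\qquad\mu_n(H1_D)\to0.$$
*Consequently $f(x)=\mathbb E\sum_{v\in I_r}f(x_v)$ for every harmonic $f$ with $|f|\le CH$.*

*Proof.* Lemma 2.2 applies with $\delta=m(s)-1$. It gives $\mu_n(H_s)\le Cr^{s-\alpha}\mu_n(H)=Cr^{s-\alpha}H(x)$, which proves the first bound. It also gives $\mu_n(H_s1_D)\to0$. Since $\mu_n(H_s)\ge H_s(x)$, we obtain $H_s(x)\le\mathbb E\sum_{I_r}H_s(x_v)$.

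Let $s=s_k\uparrow\alpha$. The first bound justifies dominated convergence, so $H(x)\le\mathbb E\sum_{I_r}H(x_v)$. As $\mu_n(H)=H(x)$, this forces $\mu_n(H1_D)\to0$. The last assertion follows from $\mu_n(f)=f(x)$. ∎

**Lemma 2.4.** *Let $G_v$ be the event that $|x_{v'}|\le1$ for $v'=v$ and all ancestors $v'$ of $v$. For every $p>\alpha$,*
$$\mathbb P\big(\sup_v|x_v|>1\big)\le C|x|^\alpha,\qquad\mathbb E\sum_v|x_v|^p1_{G_v}\le C_p|x|^\alpha.$$
*In particular $\max_{|v|=n}\|L(v)\|\to0$ almost surely.*

*Proof.* Take $\phi\equiv1$ and $x\in D=\{|y|\le1\}$. The first bound follows from $\mu_n(H)=H(x)$.

By compactness, the truncated weights $T_j1_{\{\|T_j\|\le k\}}$ satisfy (I) for large $k$. Let $H_{p,k}$ and $m_k$ be their eigenfunction and eigenvalue from Lemma 2.1.

Suppose that some $m_k>1$. Then $f=H_{p,k}1_{\{|y|\le k\}}$ satisfies $Pf\ge m_kf$ on $D$, and $f\le CH$. So $(m_k-1)\sum_{l<n}\mu_l(f1_D)\le\mu_n(f)\le CH(x)$, which gives the second bound.

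Otherwise, a limit point $\widetilde H$ of the $H_{p,k}$ satisfies $P\widetilde H\le\widetilde H$ by Fatou's lemma. As in Lemma 2.1, $\widetilde H\asymp|x|^p$. Put $q=(\alpha+p)/2$. If $m(q)\ge1$, take instead $D=\{\rho>r\}$ and use the Cauchy–Schwarz inequality:
$$H_q(x)\le\mu_n(H_q)\le Cr^{q-\alpha}H(x)+C\mu_n(H1_D)^{1/2}\widetilde H(x)^{1/2}.$$
Letting $n\to\infty$ and then $r\to0$ gives a contradiction. So $m(q)<1$. The sum in the second bound then has mean at most $C\sum_nm(q)^n|x|^q\le C'|x|^\alpha$.

Applying both bounds to small multiples of the basis vectors shows that $\sum_v\|L(v)\|^p<\infty$ almost surely. ∎

It follows that $I_r$ is finite, and that $J_n=I_r$ for large $n$ when $D=\{\rho>r\}$. Hence every solution satisfies
$$\phi(x)=\mathbb E\prod_{v\in I_r(x)}\phi(x_v).\tag{2.4}$$

### 2.3 Minimal cones

An *invariant cone* is a closed set $M\subset\mathbb K$, containing a nonzero point, such that $\lambda gM\subset M$ for all $\lambda\ge0$ and $g\in\Gamma$. It need not be convex. By compactness, every invariant cone contains a minimal one. Let $R$ be the union of the minimal cones, with $0$ removed.

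**Minimum principle.** Let $f:M\to(-\infty,\infty]$ be lower semicontinuous and homogeneous, with $f(0)=0$ and $Pf\le f$. Put $c=\min_{M\setminus\{0\}}f/H$. Then $\{f=cH\}$ is an invariant cone. In particular, $f=cH$ if $M$ is minimal. For finite $c$ this follows by considering the zero set of $f-cH$, and for $c=\infty$ it is trivial.

Let $\overline\Gamma$ be the closure of $\{\lambda g:\lambda\ge0,\ g\in\Gamma\}$. The same definitions and principle apply to left multiplication on $\overline\Gamma$. There $Pf(a)=\mathbb E\sum_jf(T_j^\top a)$, and $H$ is replaced by $\widehat H(a)=\sum_iH(ae_i)\asymp\|a\|^\alpha$.

Fix a minimal cone $\mathcal L\subset\overline\Gamma$ and a minimal cone $M_0\subset\mathbb K$.

**Lemma 2.5.** *For every $x\in R$ there is $x'\in M_0$ with $H(gx)=H(gx')$ for all $g\in\Gamma$.*

*Proof.* By the minimum principle, $H(ay)=c(y)\widehat H(a)$ for $a\in\mathcal L$ and $y\in\mathbb K$. By (I), each minimal cone $M$ contains some $y$ with $c(y)>0$, and we normalize $c(y)=1$.

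Since $|ay|\asymp\|a\|$ on $\mathcal L$, the set $\mathcal Ly$ is closed. It is an invariant cone inside $M$, so it equals $M$. Likewise $M_0=\mathcal Ly'$ with $c(y')=1$. For $x=ay$, take $x'=ay'$. ∎

Let $\mathcal B$ be the vector space of continuous harmonic $f$ such that $|f|\le CH$ and $\{\tau_\lambda f:\lambda>0\}$ is relatively compact. It contains $\mathcal H$.

**Proposition 2.6 (Liouville theorem).** *Let $f\in\mathcal B$.*

*(a) If $f=0$ on $R$, then $f=0$.*

*(b) For $x\in R$ and $g\in\Gamma$, we have $f(gx)=\dfrac{f(x)}{H(x)}H(gx)$.*

*Proof.* (a) The function $\bar f=\sup_\lambda|\tau_\lambda f|$ is continuous and homogeneous, and $P\bar f\ge\bar f$. By the minimum principle for $-\bar f$, the maximum of $\bar f/H$ is attained on an invariant cone. That cone meets $R$, where $\bar f=0$.

(b) The limit points of $\tau_rf$ as $r\to0$ form a compact subset of $\mathcal B$, invariant under the flow $\tau$. Let $\pi$ be a $\tau$-invariant probability measure on this set. Then $k(x)=H(x)^{-1}\int|h(x)|^2\pi(dh)$ is continuous and homogeneous. Expanding the square shows that
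$$Pk(x)-k(x)=\int\mathbb E\sum_j\frac1{H(x_j)}\Big|h(x_j)-\frac{h(x)}{H(x)}H(x_j)\Big|^2\pi(dh)\ge0.$$
On a minimal cone $M$, the minimum principle makes $k$ a multiple of $H$, so this integral vanishes. By continuity and separability, $\pi$-almost every $h$ satisfies the identity in (b) on $M$.

Choose such an $h$, and write $h=\lim\tau_{r_k}f$ with $r_k\to0$. Fix $s\in(\theta,\alpha)$. On $\{\rho\le1\}$ we have $|\tau_{r_k}f-h|\le\varepsilon_k|y|^s$ with $\varepsilon_k\to0$. By Lemma 2.3, for large $k$,
$$|f(x)-\tau_{1/r_k}h(x)|\le\varepsilon_kr_k^{\alpha-s}\,\mathbb E\sum_{I_{r_k}}|x_v|^s\le C\varepsilon_kH(x).$$
Each $\tau_{1/r_k}h$ satisfies the identity on $M$. Hence so does $f$. ∎

## 3. A reference solution

### 3.1 A priori estimates

Suppose the transform $\phi$ of $X$ takes values in $[0,1]$. Put
$$u=1-\phi,\qquad U(r)=\sup_{|x|\le r}u(x),\qquad\bar u(x)=\int_0^1u(tx)\,dt.$$
Then $U(kr)\le k^2U(r)$ for $k\in\mathbb N$. With constants depending only on $d$,
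$$\bar u(x)\asymp\mathbb E\min(1,|\langle x,X\rangle|^\kappa),\qquad U(r)\asymp\mathbb E\min(1,|rX|^\kappa).\tag{3.1}$$

**Lemma 3.1.** *Let $0<s<\alpha$. There are $n_0,\varepsilon_0,C>0$ such that the following holds for every such $\phi$ satisfying*
$$u\ge\tfrac12(1-\mathcal S^n\phi)\quad\text{for all }n\le n_0.\tag{3.2}$$

*(a) If $U(r)\le\varepsilon_0$, then $U(\lambda r)\le C\lambda^sU(r)$ for all $\lambda\le1$.*

*(b) Near $0$ we have $u(x)\asymp U(|x|)$, with constants that may depend on $u$.*

*Proof.* Let $\Omega_{n,k}$ be the event that generation $n$ has at most $k$ vertices, all with $\|L(v)\|\le k$. If $k^3U(|x|)\le1$, then $\sum_{|v|=n}u(x_v)\le1$ on this event. Since $1-e^{-t}\ge t/2$ on $[0,1]$, (3.2) gives
$$u(x)\ge\tfrac14\,\mathbb E\Big[\sum_{|v|=n}u(x_v);\,\Omega_{n,k}\Big]\qquad(n\le n_0).\tag{3.3}$$
By integration the same inequality holds for $\bar u$.

On $\mathbb S\times\mathbb S$, consider
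$$(x,y)\mapsto\sum_{n\le k}\mathbb E\big[\#\{|v|=n:|\langle x_v,y\rangle|>1/k\};\,\Omega_{n,k}\big].$$
These functions are lower semicontinuous and increase with $k$. By (I), they are eventually positive at every point. So one of them, with index $k_1$ say, has a positive lower bound. Taking $n_0\ge k_1$ and combining (3.1) with (3.3) gives
$$U(|x|)\le C_0\bar u(x)\quad\text{whenever }k_1^3U(|x|)\le1.\tag{3.4}$$

(a) Fix $y\in\mathbb S$. There are $n$ and $\delta<1$ with
$$\mathbb E\#\{|v|=n:|y_v|\ge\delta\}>4C_0\delta^{-s}.$$
Otherwise, for $\max(s,\theta)<t<\alpha$, the quantity
$$\mathbb E\sum_{|v|=n}|y_v|^t\le\mathbb E\sum_{|v|=n}|y_v|^\alpha+4C_0\int_0^1t\delta^{t-s-1}d\delta$$
would be bounded in $n$, contradicting $m(t)>1$.

Choose $k$ so that the strict inequality persists on $\Omega_{n,k}$. Take $n_0\ge n$ and $\varepsilon_0=(kk_1)^{-3}$. If $U(r)\le\varepsilon_0$, then (3.3) and (3.4) give $U(r)\ge\bar u(ry)\ge\delta^{-s}U(\delta r)$. Iterating proves (a).

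(b) On the orthant $u\ge\bar u$, so (3.4) suffices. On $\mathbb R^d$, assume $u\not\equiv0$. By (a), the exponents $u(r\,\cdot)/U(r)$ are relatively compact as $r\to0$. A limit point $f$ is nonzero, and $Pf\le4f$ by (3.3). Its zero set is therefore a closed, $\Gamma$-invariant additive subgroup.

Suppose this subgroup contains some $x\ne0$. By Lemma 2.3 applied to $H$, the orbit $\Gamma x$ contains arbitrarily short nonzero vectors. So the identity component of the subgroup is a nonzero invariant subspace. By (I) it is $\mathbb R^d$, which is impossible. Thus every limit point is positive on $\mathbb S$, and (b) follows by compactness. ∎

If $\phi$ is any solution, then $|\phi|^2$ is a transform and satisfies (3.2) for all $n$, by Jensen's inequality. If $\alpha>\kappa$, take $s\in(\kappa,\alpha)$. Then (a) and (3.1) force $|\phi|\equiv1$. This proves the first assertion of Theorem 1. **From now on $\alpha\le\kappa$.**

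### 3.2 Existence

**Lemma 3.2.** *There is a solution $\phi_*=1-u_*\not\equiv1$, with values in $[0,1]$, such that*
$$u_*(x)\le u_*(tx)\le t^\alpha u_*(x)\qquad(t\ge1).\tag{3.5}$$

*Proof.* For $\varepsilon\in(0,1)$ and $b\ge0$, put
$$\lambda=1-\frac{\varepsilon}{1+b},\qquad F(x)=\varepsilon\sum_v\lambda^{|v|}\big(1-e^{-bH(x_v)}\big),\qquad\phi=\mathbb Ee^{-F}.$$
Since $\mathbb EF\le\varepsilon bH/(1-\lambda)$, the function $\phi$ is a transform. The same termwise estimate shows that $U(1)$ is continuous in $b$. It vanishes at $b=0$. By concavity of $1-e^{-t}$, the function $u=1-\phi$ satisfies (3.5) and
$$u\ge\lambda^n(1-\mathcal S^n\phi),\qquad u\le\varepsilon+1-\mathcal S\phi.$$

For small $\varepsilon$, Lemma 3.1 therefore applies with $s=\theta$. If $U(1)<\varepsilon_0$ for all $b$, then $u(x)\le C|x|^\theta$ uniformly in $b$. This is impossible, because the root term gives $\liminf_{b\to\infty}u(x)\ge1-e^{-\varepsilon}$ for every $x\ne0$.

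So we can choose $b=b(\varepsilon)$ with $U(1)=\varepsilon_0$. The resulting functions $u$ are dominated by $C|x|^\theta$. Any limit point as $\varepsilon\to0$ has the required properties. ∎

Fix $x^\circ\in M_0$ with $H(x^\circ)=1$, and define
$$V(r)=u_*(rx^\circ),\qquad\ell(r)=r^{-\alpha}V(r).$$
By (3.5) and Lemma 3.1, $V$ is positive and nondecreasing, $\ell$ is nonincreasing, and $u_*(x)\asymp V(|x|)$ on $\mathbb K$. Moreover, for every $s<\alpha$,
$$V(\lambda r)\le\lambda^\alpha V(r)\quad(\lambda\ge1),\qquad V(\lambda r)\le C_s\lambda^sV(r)\quad(\lambda,r\le1).\tag{3.6}$$

**Lemma 3.3.** *Let $\phi_k$ be solutions and let $a_k\to0$ be positive. Suppose that $f_k=(1-\phi_k)/a_k$ satisfies $|f_k(x)|\le C(|x|^\theta+|x|^\alpha)$. Then $(f_k)$ is relatively compact, and its limit points are harmonic exponents.*

*Proof.* The $f_k$ are exponents, so the bound gives compactness. Now apply dominated convergence to the identity $f_k(x)=\mathbb E\sum_jf_k(x_j)\prod_{i<j}\phi_k(x_i)$. ∎

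**Lemma 3.4.** *As $r\to0$, we have $u_*(r\,\cdot)/V(r)\to H$ locally uniformly on $M_0$. In particular, $\ell$ is slowly varying at $0$.*

*Proof.* Lemma 3.3 applies by (3.6). Let $f$ be a limit point. By (3.5), $\tau_\lambda f$ increases as $\lambda\downarrow0$. Its limit is lower semicontinuous, homogeneous and harmonic. On $M_0$ this limit therefore equals $cH$ for some $c\in[1,\infty]$, and $f\le cH$ there.

Let $c'<c$. By compactness, $f\ge c'H$ on $M_0\cap\{\rho\le r\}$ for some $r>0$. For $x\in M_0$, Lemma 2.3 then gives
$$f(x)\ge\mathbb E\sum_{I_r}f(x_v)\ge c'H(x).$$
Thus $c<\infty$ and $f=cH$ on $M_0$. Evaluating at $x^\circ$ gives $c=1$. ∎

### 3.3 The associated random variables

By Lemma 2.4, the martingale limit of $\phi_*$ is $e^{-W_*(x)}$, where
$$W_*(x)=\lim_n\sum_{|v|=n}u_*(x_v).$$
By (3.5), $\mathbb P(W_*(x)=\infty)\le u_*(\lambda x)$ for all $\lambda\in(0,1)$. So $W_*(x)$ is finite. Applying this to the basis vectors gives
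$$B:=\sup_n\sum_{|v|=n}V(\|L(v)\|)<\infty\quad\text{a.s.}\tag{3.7}$$

For $x\in M_0$, Lemma 3.4 gives $u_*(x_v)=\ell(\|L(v)\|)H(x_v)+o(V(\|L(v)\|))$. Hence $W_n^H(x)\to W_*(x)$. With $x'$ as in Lemma 2.5, it follows that
$$W(x):=\lim_nW_n^H(x)=W_*(x')\qquad(x\in R).$$
With $W(0)=0$, we have
$$W(\lambda x)=\lambda^\alpha W(x),\qquad W(x)=\sum_j[W]_j(x_j),\qquad\mathbb E\big(1-e^{-W(x)}\big)=u_*(x')>0.\tag{3.8}$$

**Lemma 3.5.** *For $x\ne0$ and $\theta<s<\alpha$, the variables*
$$\Theta_r(x)=V(r)\sum_{v\in I_r(x)}|x_v/r|^s$$
*are tight as $r\to0$.*

*Proof.* By dominated convergence, $PH_s(y)-P_{\phi_*}H_s(y)=o(|y|^s)$ as $y\to0$. So there are $\delta>0$ and $r_0\le1$ such that $P_{\phi_*}H_s\ge(1+\delta)H_s$ on $\{|y|\le r_0\}$.

Also $P_{\phi_*}H\le H$ and $P_{\phi_*}u_*\le u_*$. The latter says that, among independent trials with success probabilities $u_*(y_j)$, exactly one success is no more likely than at least one.

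Suppose first that $x\in D=\{\rho>r\}\cap\{|y|\le r_0\}$. By (3.6),
$$V(r)r^{-s}H_s(y)\le C\big(u_*(y)+H(y)\big)\qquad(|y|>\eta r).$$
Lemma 2.2 with $\phi=\phi_*$ therefore gives $V(r)r^{-s}\mu_n(H_s)\le C$.

Put $\Pi_r=\prod_{I_r}\phi_*(x_v)$. Fatou's lemma yields
$$\mathbb E\big[\Theta_r\Pi_r;\ \sup_v|x_v|\le r_0\big]\le C.$$
By (2.4), $\mathbb P(\Pi_r<1/2)\le2u_*(x)$. Together with Lemma 2.4, this gives
$$\mathbb P(\Theta_r(x)>K)\le2C/K+2u_*(x)+C|x|^\alpha.$$
For general $x$, use $\Theta_r(x)\le\lambda^{-\alpha}\Theta_{\lambda r}(\lambda x)$ for $\lambda\le1$. Choose $\lambda$ small and then $K$ large. ∎

## 4. Tame solutions

Call a transform *tame* if $|1-\phi(x)|\le CV(|x|)$ on $\mathbb K$. For a tame solution, the functions $(1-\phi(r\,\cdot))/V(r)$ are relatively compact as $r\to0$, by Lemma 3.3. Their limit points lie in $\mathcal H$, because $V$ is regularly varying.

**Lemma 4.1.** *Let $x\in R$.*

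*(a) As $r\to0$, the variable $\Sigma_r=\ell(r)\sum_{I_r(x)}H(x_v)$ converges in law to $W(x)$.*

*(b) Let $\phi_k$ be solutions and $r_k\to0$. Suppose that $f_k=(1-\phi_k(r_k\,\cdot))/V(r_k)$ converges to $f\in\mathcal H$, and that $|f_k(y)|\le C|y|^t$ on $\{\rho\le1\}$ for some $t\in(\theta,\alpha)$. With $z_k=\tau_{1/r_k}f(x)/H(x)$,*
$$\phi_k(x)-\mathbb Ee^{-z_kW(x)}\to0.$$

*Proof.* In the setting of (b), fix $s\in(\theta,t)$. Then $|f_k-f|\le\varepsilon_k|y|^s$ on $\{\rho\le1\}$, with $\varepsilon_k\to0$. Proposition 2.6(b) gives
$$\sum_{I_{r_k}}(1-\phi_k(x_v))=z_k\Sigma_{r_k}+O(\varepsilon_k\Theta_{r_k}),\qquad\sum_{I_{r_k}}|1-\phi_k(x_v)|^2\le CV(r_k)\Theta_{r_k}.$$
For complex $\zeta_v$ with $|\zeta_v|\le1$,
$$\Big|\prod\zeta_v-e^{-\sum(1-\zeta_v)}\Big|\le\sum|1-\zeta_v|^2.\tag{4.1}$$
So (2.4) and Lemma 3.5 imply
$$\phi_k(x)-\mathbb Ee^{-z_k\Sigma_{r_k}}\to0.\tag{4.2}$$

Apply (4.2) along subsequences to $\phi_k=\phi_*(\lambda\,\cdot)$ and $x\in M_0$. Here $z_k=\lambda^\alpha$, by Lemma 3.4. Hence
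$$\mathbb Ee^{-\lambda^\alpha\Sigma_r}\to\phi_*(\lambda x)=\mathbb Ee^{-\lambda^\alpha W(x)}.$$
This proves (a) on $M_0$, and Lemma 2.5 extends it to $R$. The $z_k$ are bounded with nonnegative real part, so (b) follows from (a) and (4.2). ∎

**Proposition 4.2.** *Theorem 1(a) holds, and $\Psi\mapsto\phi^\Psi$ is a bijection from $\mathcal H$ onto the tame solutions. The martingale limit of $\phi^\Psi$ is $e^{-W^\Psi}$.*

*Proof.* For $\Psi\in\mathcal H$, let $\mathcal C_\Psi$ be the set of transforms satisfying
$$\phi(x)=\mathbb E\exp\Big(-\frac{\Psi(x)}{H(x)}W(x)\Big)\quad\text{for all }x\in R.\tag{4.3}$$

*Step 1: every tame solution lies in some $\mathcal C_\Psi$.* Choose $r_k\to0$ such that $(1-\phi(r_k\,\cdot))/V(r_k)\to f\in\mathcal H$ and $\tau_{1/r_k}f\to\Psi\in\mathcal H$. Apply Lemma 4.1(b) with $\phi_k=\phi$.

*Step 2: the elements of $\mathcal C_\Psi$ are uniformly tame.* On $R$, (3.8) gives
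$$|1-\phi(x)|\le\mathbb E\min(2,CW(x))\le C'V(|x|).$$
By (I), the set $R$ contains a basis if $\mathbb K=\mathbb R^d$. On the orthant, it contains finitely many vectors whose sum has positive coordinates. Subadditivity of $|1-\phi|^{1/2}$, together with symmetry or monotonicity respectively, extends the bound to $\mathbb K$.

*Step 3: $\mathcal C_\Psi$ contains a solution.* This set is convex, and compact by Step 2. By (3.7),
$$|W_n^\Psi(x)|\le CB|x|^\alpha.\tag{4.4}$$
So the transforms $\mathbb Ee^{-W_n^\Psi}$ have a limit point. It lies in $\mathcal C_\Psi$, because $W_n^\Psi=(\Psi/H)W_n^H$ on $R$ by Proposition 2.6(b).

The same proposition and (3.8) give $\mathcal S\mathcal C_\Psi\subset\mathcal C_\Psi$. The map $\mathcal S$ is continuous on $\mathcal C_\Psi$ by bounded convergence. The Schauder–Tychonoff theorem provides a fixed point.

*Step 4: every solution $\phi\in\mathcal C_\Psi$ satisfies*
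$$\frac{1-\phi(r\,\cdot)}{V(r)}-\tau_r\Psi\to0\quad\text{locally uniformly as }r\to0.\tag{4.5}$$
For bounded $z$ with $\operatorname{Re}z\ge0$, and all $t\ge0$,
$$|1-e^{-zt}-z(1-e^{-t})|\le C(1-e^{-t})^2.$$
For $x\in R$, (3.8) and Lemma 3.4 give
$$\mathbb E\big(1-e^{-W(rx)}\big)^2=2u_*(rx')-u_*(2^{1/\alpha}rx')=o(V(r)).$$
So (4.5) holds pointwise on $R$. The left side of (4.5) is relatively compact, and its limit points lie in $\mathcal B$ and vanish on $R$. By Proposition 2.6(a) they vanish everywhere.

*Step 5: conclusion.* Use (4.5) with $r=\|L(v)\|$ at the point $x_v/r$. Together with (3.7) and (4.1), it gives
$$\Phi_n(x)-e^{-W_n^\Psi(x)}\to0\quad\text{a.s., for each }x\in\mathbb K.$$
By Step 3, this applies to $t\Psi$ for every rational $t>0$. Thus $e^{-tW_n^\Psi(x)}$ converges for all such $t$, and so the bounded sequence $W_n^\Psi(x)$ converges.

By (4.4), the exponents $W_n^\Psi$ are almost surely relatively compact. Convergence on a countable dense set therefore implies locally uniform convergence. Hence $\Phi=e^{-W^\Psi}$, and $\phi^\Psi$ is the only solution in $\mathcal C_\Psi$. Its asymptotic behaviour is (4.5).

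Finally, if $\phi^\Psi=\phi^{\Psi'}$, then $\Psi-\Psi'=o(|x|^\alpha)$ at $0$. Lemma 2.3 with $r\to0$ gives $\Psi=\Psi'$. ∎

## 5. Proof of Theorem 1(b) and (c)

**Lemma 5.1.** *Let $\phi$ be any solution, and put $A(r)=\sup_{|x|\le r}(1-|\phi(x)|^2)$. Then $A\le CV$. If $|\Phi(x)|=1$ almost surely for every $x$, then $A(r)=o(V(r))$ as $r\to0$.*

*Proof.* Put $p=\mathbb P(W(x^\circ)>0)/3>0$, and let $x$ be a positive multiple of $x^\circ$. For $\eta>0$,
$$\Sigma_r\le V(r)\,\#\{v\in I_r:|x_v|>\eta r\}+\eta^{\alpha-s}\Theta_r.$$
By Lemmas 3.5 and 4.1(a), there are $\eta,c>0$ such that, for small $r$, this cardinality is at least $c/V(r)$ with probability at least $p$. By Lemma 3.1(b), each vertex counted has $1-|\phi(x_v)|^2\ge c'A(r)$. Hence
$$|\phi(x)|^2\le\mathbb E\prod_{I_r}|\phi(x_v)|^2\le1-p+p\exp\big(-c_xA(r)/V(r)\big).\tag{5.1}$$
If $A/V$ were unbounded, we would have $|\phi|^2\le1-p$ on the whole open ray through $x^\circ$. This contradicts continuity at $0$.

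For the second claim, take $D=\{\rho>r\}$. By Jensen's inequality, the middle term of (5.1) is at least $\mathbb E\prod_{J_n}|\phi(x_v)|^2$. As $r\to0$, this tends to $\mathbb E|\Phi_n(x)|^2$, which tends to $1$ as $n\to\infty$. So the middle term tends to $1$, and $A/V\to0$. ∎

On the orthant, $1-\phi\le1-\phi^2$. So every solution is tame, and Theorem 1 is proved in that setting.

Now let $\mathbb K=\mathbb R^d$. Let the solution $\phi$ be the transform of $X$, and let $X'$ be an independent copy of $X$. By (3.1) and Lemma 5.1, $\mathbb E\min(1,|r(X-X')|^2)\le CV(r)$. Restrict to an event of positive probability on which $X'$ is bounded, and use $\min(1,r^2)\le CV(r)$. This gives
$$\mathbb E\min(1,|rX|^2)\le CV(r).\tag{5.2}$$
Put $b(r)=\mathbb E[X;|X|\le1/r]$. Then (5.2) implies
$$|1-\phi(x)+i\langle x,b(r)\rangle|\le CV(r)\qquad(|x|\le r),\tag{5.3}$$
$$|b(r)-b(r')|\le CV(r)/r\qquad(r\le r'\le2r).\tag{5.4}$$

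### The case $\alpha<1$

Sum (5.4) over the scales $2^kr$, $k\ge0$, and use (3.6). This gives $|b(r)|\le CV(r)/r$. By (5.3), $\phi$ is tame.

### The case $\alpha=1$

By (5.3), it suffices to show that $\beta(r)=|b(r)|/\ell(r)$ is bounded. Suppose it is not. Since $\beta\le1/V$, we can choose $t_k\to0$ with $\beta(t_k)\to\infty$ and $\beta\le2\beta(t_k)$ on $[t_k,\infty)$. We may assume that $b(t_k)/|b(t_k)|$ converges to a unit vector $w$. Put
$$a_k=t_k|b(t_k)|=V(t_k)\beta(t_k),\qquad f_k=\frac{1-\phi(t_k\,\cdot)}{a_k}.$$
Note that $a_k\le\mathbb E\min(1,t_k|X|)\to0$.

By (5.4) and monotonicity of $\ell$,
$$|b(t)-b(t')|\le C\big(1+\log(t'/t)\big)\ell(t)\qquad(t\le t').$$
Combining this with (5.3) and (3.6) gives three facts:

- $|f_k(x)|\le C|x|$ for $|x|\ge1$;
- $|f_k(x)|\le C_s|x|^s$ for $|x|\le1$ and every $s<1$;
- $f_k(x)\to-i\langle x,w\rangle$ for every $x$.

By Lemma 3.3 the convergence is locally uniform, and the limit lies in $\mathcal H$.

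Choose $r_k\to0$ with $V(r_k)=a_k$. By (3.6), $\lambda_k=t_k/r_k\le1/\beta(t_k)\to0$. Apply Lemma 4.1(b) to the solutions $\phi_k=\phi(\lambda_k\,\cdot)$. For $x\in R$ it gives
$$1=\lim_k\phi(\lambda_kx)=\mathbb E\exp\Big(i\frac{\langle x,w\rangle}{H(x)}W(x)\Big).$$
Replacing $x$ by its positive multiples shows that $\langle x,w\rangle W(x)=0$ almost surely. Thus $w$ is orthogonal to $R$, which spans $\mathbb R^d$. This contradiction shows that $\phi$ is tame, and completes the proof of (b).

### The case $1<\alpha\le2$

By (5.2), and (3.6) with $s>1$,
$$\mathbb E[|X|;|X|>1/r]\le\frac Cr\sum_{k\ge0}2^kV(2^{-k}r)\le C'\frac{V(r)}r\qquad(r\le1).$$
So every solution is integrable. With $w=\mathbb EX$, (5.3) gives $\log\phi(x)=i\langle x,w\rangle+O(u_*(x))$ near $0$.

Put $Z_n=\sum_{|v|=n}L(v)w$. For large $n$,
$$\Phi_n(x)=e^{i\langle x,Z_n\rangle-\chi_n(x)},\qquad\operatorname{Re}\chi_n\ge0,\qquad\limsup_n|\chi_n(x)|\le CW_*(x)\le C'B|x|^\alpha.$$
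For each $k\in\mathbb N$, the sequence $\Phi_n(x/k)^k$ converges, and
$$\limsup_n\big|\Phi_n(x/k)^k-e^{i\langle x,Z_n\rangle}\big|\le C'B|x|^\alpha k^{1-\alpha}.$$
So $e^{i\langle x,Z_n\rangle}$ converges almost surely for each $x$. By Fubini's theorem and the Riemann–Lebesgue lemma, $Z_n$ converges almost surely to a finite limit $Z$. Clearly $Z=\sum_jT_j[Z]_j$.

The function $\Phi^0(x)=e^{-i\langle x,Z\rangle}\Phi(x)$ satisfies (2.1). Its mean is a pointwise limit of characteristic functions, and
$$\mathbb E|1-\Phi^0(x)|\le\mathbb E\min(2,CW_*(x))\le C'u_*(x).$$
So $\mathbb E\Phi^0$ is a tame solution. By Proposition 4.2, $\Phi^0=e^{-W^\Psi}$ for some $\Psi\in\mathcal H$.

The law of $Z$ solves (1.1), so $Z$ is integrable. Since $\phi(x)-\mathbb Ee^{i\langle x,Z\rangle}=o(|x|)$, we have $\mathbb EZ=w$. Therefore $Z_n=\mathbb E[Z\mid\mathcal F_n]$, so $w\in\mathcal E$ and $Z=Z^w$.

Conversely, for $(w,\Psi)\in\mathcal E\times\mathcal H$, the random characteristic function $\exp(i\langle\cdot,Z^w\rangle-W^\Psi)$ satisfies (2.1). Its mean is therefore a solution. This solution determines $w$, which is its first moment. Through its martingale limit it then determines $e^{-W^\Psi}$, and hence $\Psi$. This proves (c). ∎

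## 6. Proofs of Theorems 2 and 3

### Proof of Theorem 2

Let $g\in\Gamma$ be proximal. Then $\lim_n(g/\lambda_g)^{2n}\in\overline\Gamma$ is a rank-one projection $x\mapsto\langle x,y\rangle e$. By (I), every minimal cone contains $e$ or $-e$. Choose the sign so that $e\in M_0$. Distinct minimal cones meet only at $0$. So the only minimal cones are $M_0$ and, if $\mathbb K=\mathbb R^d$, the cone $-M_0$.

Let $\Psi\in\mathcal H$. By Proposition 2.6(b) applied to $g^2$, the function $\tau_{\lambda_g^2}\Psi-\Psi\in\mathcal B$ vanishes on the ray through $e$. By the same identity and minimality, it vanishes on $M_0$. By Hermitian symmetry it vanishes on $R$, and hence everywhere.

Since $g$ was arbitrary, the density hypothesis makes $\Psi$ homogeneous. Thus $\Psi=zH$ on $M_0$ for a constant $z$, and $z$ determines $\Psi$ by Proposition 2.6(a).

On the orthant, or if $M_0=-M_0$, we have $z\ge0$ and hence $\Psi=zH$. If $\mathbb K=\mathbb R^d$ and $M_0\ne-M_0$, then $-e\notin M_0$, so $\langle x,y\rangle\ge0$ on $M_0$. The dual cone of $M_0$ is then a nontrivial closed convex cone preserved by the weights. This proves (b).

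In case (a), construct the measures of Lemma 2.1, and hence $\sigma$, on the preserved cone. Choose $M_0$ inside its dual cone. By (2.2), each function $\int\psi(\langle x,y\rangle)\sigma(dy)$ lies in $\mathcal H$, and it equals $\psi(1)H$ on $M_0$. Given $\Psi\in\mathcal H$, the strictly stable exponent $\psi(t)=\Psi(tx^\circ)$ has $\psi(1)=z$, so it reproduces $\Psi$. ∎

### Analyticity of $m$

The next lemma is known for proximal semigroups, under various further hypotheses; see [GL, Ha]. We use the same transfer-operator method on a suitable exterior power.

**Lemma 6.1.** *If $\mathbb E\sum_j\|T_j\|^p<\infty$ for some $p>\alpha$, then $m$ is analytic near $\alpha$ and $m''(\alpha)>0$.*

*Proof.* By minimality, all nonzero elements of $\mathcal L$ have the same rank $q$. Write $\tilde a=\wedge^qa$. By compactness, $\|\tilde a\|\asymp\|a\|^q$ on $\mathcal L$.

Let $\Lambda$ be the compact set of lines $\operatorname{range}\tilde a$, for $a\in\mathcal L\setminus\{0\}$. Represent lines by unit vectors and use the metric $|\xi\wedge\xi'|$. With $g_j=T_j^\top$, define
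$$\mathcal P_sf(\xi)=\mathbb E\sum_j|\tilde g_j\xi|^{s/q}f(\tilde g_j\xi)\qquad(\xi\in\Lambda).$$
Lemma 2.1 gives $\mathcal P_s^n1\asymp m(s)^n$ for $s\in[\theta,p]$.

*Contraction.* Fix $0<2\gamma<\min(1,\theta/q)$, and put
$$F_s(a)=\|\tilde a\|^{\operatorname{Re}s/q-2\gamma}\,\|\wedge^2\tilde a\|^\gamma.$$
The function $F_\alpha$ is continuous and homogeneous, and it vanishes on matrices of rank at most $q$. Since $\mathbb E\sum_{|v|=n}\|L(v)\|^\alpha$ is bounded, the functions $P^nF_\alpha$ are equicontinuous on bounded subsets of $\overline\Gamma$. So $\bar F=\limsup_nP^nF_\alpha$ is continuous, and $P\bar F\ge\bar F$.

The maximum of $\bar F/\widehat H$ is attained on an invariant cone. Take $a\neq0$ in that cone and $a'\in\mathcal L\setminus\{0\}$. By (I), $a'ga\ne0$ for some $g\in\Gamma$. This matrix lies in the cone and has rank at most $q$. Hence $\bar F=0$, so $P^nF_\alpha(\mathrm{Id})\to0$.

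*Perturbation.* Let $[f]_\gamma$ be the Hölder seminorm. If $0<|b\xi|\le|b\xi'|$ for a linear map $b$, the distance between the lines $b\xi$ and $b\xi'$ is at most $\|\wedge^2b\|\,|\xi\wedge\xi'|/|b\xi|^2$. For $\theta<\operatorname{Re}s<p$, this gives
$$[\mathcal P_s^nf]_\gamma\le P^nF_s(\mathrm{Id})\,[f]_\gamma+C_s\|f\|_\infty\,\mathbb E\sum_{|v|=n}\|L(v)\|^{\operatorname{Re}s}.$$
So $\mathcal P_s$ is locally bounded on $C^\gamma(\Lambda)$. Being pointwise analytic, it is an analytic family of operators.

By the theorem of Ionescu Tulcea and Marinescu [ITM], this inequality makes $\mathcal P_\alpha$ power-bounded and quasi-compact. The Cesàro averages of $\mathcal P_\alpha^n1$ converge to a positive fixed function $h$.

Any real fixed function $f$ gives a continuous homogeneous harmonic function $\|\tilde a\|^{\alpha/q}f(\operatorname{range}\tilde a)$ on $\mathcal L$. This must be a multiple of $\widehat H$, so the eigenvalue $1$ is simple. Perturbation theory gives an analytic eigenvalue and an analytic eigenfunction $h_s$ with $h_\alpha=h$. For real $s$ near $\alpha$, the function $h_s$ is positive, so the eigenvalue is $m(s)$.

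*Strict convexity.* Let $\mu=\mathbb E\sum_j\delta_{g_j}$ and
$$\omega_s(\xi,g)=\frac sq\log|\tilde g\xi|+\log h_s(\tilde g\xi)-\log h_s(\xi).$$
Then $\int e^{\omega_s(\xi,g)}\mu(dg)=m(s)$. Consider a stationary version of the Feller chain on $\Lambda$ that chooses $g$ with law $e^{\omega_\alpha(\xi,g)}\mu(dg)$ and moves to $\tilde g\xi$.

Differentiating twice shows that $m''(\alpha)$ is the stationary mean of $(\partial_s\omega)^2+\partial_s^2\omega$ at $s=\alpha$. The second term has mean zero by stationarity.

If $m''(\alpha)=0$, then $\partial_s\omega=0$ almost surely. Summing along the chain shows that $\log|\tilde g^{(n)}\cdots\tilde g^{(1)}\xi|$ is uniformly bounded, where the $g^{(i)}$ are the successive choices. The stationary mean of $\mathcal P_\theta^nh/h$ is then bounded in $n$. This contradicts $m(\theta)>1$. ∎

### Proof of Theorem 3

As in Lemma 2.1, for $s\in[\theta,\alpha]$ there is a probability measure $\nu_s$ on $M_0\cap\mathbb S$ with $\nu_s(Pf)=m(s)\nu_s(f)$ for all continuous $s$-homogeneous $f$.

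For continuous $\alpha$-homogeneous $f$, the Cesàro averages of $P^nf$ are equicontinuous on $M_0\cap\mathbb S$. Any limit point is harmonic, so it equals $cH$, and necessarily $c=\nu_\alpha(f)/\nu_\alpha(H)$. Hence $\nu_\alpha$ is unique, and $\nu_s\to\nu_\alpha$ as $s\uparrow\alpha$. The cone over the support of $\nu_\alpha$ is invariant, so it is $M_0$.

Put $G=Pu_*-u_*\ge0$. For $\theta<s<\alpha$, the function $f_s(x)=\int_0^\infty u_*(rx)r^{-s-1}dr$ is continuous and $s$-homogeneous. Therefore
$$(m(s)-1)\,\nu_s(f_s)=\iint G(rx)\,r^{-s-1}dr\,\nu_s(dx).\tag{6.1}$$

We may increase $s_0$ so that $s_0>\max(\theta,\alpha/2)$. Put $\Xi=C\sum_j\|T_j\|^{s_0}$. By (3.6) and Bonferroni's inequality, for $x\in\mathbb S$,
$$G(rx)\le\mathbb E\min(r^{s_0}\Xi,\,r^{2s_0}\Xi^2).$$
The integral of this bound against $r^{-s-1}dr$ is $C_s\mathbb E\Xi^{s/s_0}$, which is finite for $s_0<s\le\alpha$. By dominated convergence, the right side of (6.1) tends to its finite value at $s=\alpha$.

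This value is positive. Otherwise $G=0$ on $M_0$. Since $u_*>0$ away from $0$, each generation would then contain at most one nonzero $x_v$, for $x\in M_0$. Jensen's inequality would bound $\mathbb E\sum_{|v|=n}|x_v|^\theta$ uniformly in $n$, contradicting $m(\theta)>1$.

By Lemma 3.4, as $s\uparrow\alpha$, uniformly on $M_0\cap\mathbb S$,
$$f_s(x)\sim H(x)\int_0^1\ell(r)r^{\alpha-s-1}dr.$$
So (6.1) gives, for some $c>0$,
$$\int_0^\infty e^{-\varepsilon t}\ell(e^{-t})\,dt\sim\frac c{m(\alpha-\varepsilon)-1}\qquad(\varepsilon\downarrow0).$$
The right side is asymptotic to $c'/\varepsilon$ in case (a). By Lemma 6.1, it is asymptotic to $c'/\varepsilon^2$ in case (b). Karamata's Tauberian theorem and the monotone density theorem [BGT, Section 1.7] give $\ell(e^{-t})\to c'$ and $\ell(e^{-t})\sim c't$, respectively. ∎

**Remark.** In case (b), (3.7) implies $\sum_{|v|=n}\|L(v)\|^\alpha\to0$. Also $H(x_v)\big|\log(|x_v|/\|L(v)\|)\big|\le C_x\|L(v)\|^\alpha$. Hence, for any bounded function $k$,
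$$\sum_{|v|=n}\big(-\log|x_v|+k(x_v)\big)H(x_v)\to c^{-1}W^H(x)\quad\text{a.s.}$$
In particular, the derivative martingale of [KM] converges to a nontrivial limit under the hypotheses of Theorem 3(b).

## 7. Proof of Theorem 4

**Convergence of the series in (b).** We truncate as in the scalar critical case [BuK, KoM]. By Lemma 2.4,
$$\mathbb E\sum_v|\langle x_v,Q(v)\rangle|^p1_{G_v}\le C|x|^\alpha.$$
If $\alpha<1$, take $p\le1$. Then $\sum_v\langle x_v,Q(v)\rangle1_{G_v}$ converges absolutely.

If $1\le\alpha<2$ and $\mathbb EQ=0$, take $p\le2$. By the von Bahr–Esseen inequality, the partial sums over generations form a martingale whose $p$-th moments are at most $C|x|^\alpha$.

In both cases, all the events $G_v$ occur with probability at least $1-C|x|^\alpha$. Scaling $x$ towards $0$ proves almost sure convergence of the untruncated series. In the centred case, Doob's inequality and scaling also give
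$$\mathbb P\Big(\sup_n\Big|\sum_{|v|<n}L(v)Q(v)\Big|>t\Big)\le Ct^{-\alpha}.\tag{7.1}$$

**(a)** Every $w\in\mathcal E$ is fixed by $\mathbb E\sum_jT_j$. Conversely, for a fixed vector $w$, put $Q=\sum_jT_jw-w$. Then
$$\sum_{|v|=n}L(v)w=w+\sum_{|v|<n}L(v)Q(v),$$
and (7.1) gives uniform integrability.

**(b)** Write $e(x,z)$ for $e^{i\langle x,z\rangle}$ or $e^{-\langle x,z\rangle}$, according to the setting. Let $Z_n^*$ be the partial sums, and include the $Q(v)$ in the filtration. If $\phi$ is the transform of an inhomogeneous solution, then $e(x,Z_n^*)\Phi_n(x)$ is a bounded martingale. So $\Phi_n(x)$ converges in probability to some $\Phi(x)$ satisfying (2.1), and
$$\phi(x)=\mathbb E[e(x,Z^*)\Phi(x)].$$
The function $\mathbb E\Phi$ is a pointwise limit of transforms. It is continuous at $0$, because $|\mathbb E\Phi(x)-\phi(x)|\le\mathbb E|1-e(x,Z^*)|$. It is therefore a homogeneous solution with martingale limit $\Phi$, and Sections 4 and 5 identify $\Phi$. The converse follows from $Z^*=Q+\sum_jT_j[Z^*]_j$.

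**(c)** By (4.5), the compound Poisson exponents $(1-\phi^\Psi(r\,\cdot))/V(r)$ converge to $\Psi$. So their Lévy measures $\mathbb P(rY\in\cdot)/V(r)$ converge to that of $\Psi$ away from $0$.

The solution $Z^w$ has martingale limit $e^{i\langle x,Z^w\rangle}$. By Lemma 5.1, (3.1) and symmetrization, $\mathbb P(|Z^w|>1/r)=o(V(r))$. So the shift does not affect the limit.

**(d)** We go through the uses of (I).

- In Lemmas 2.1 and 2.4, take the uniform measure on the sphere. Then $H_s$ is a multiple of $|x|^s$.
- A closed subsemigroup of $O(d)$ is a group, so $R=\mathbb R^d\setminus\{0\}$. Lemma 2.5 holds with any $x'\in M_0$ of the same length as $x$.
- The functions constructed in Lemma 3.2 are radial and radially increasing. So (3.4) and Lemma 3.1(b) are immediate for them, and Lemma 3.1(a) follows as before.
- Lemma 3.1 is otherwise used only for $\alpha>2$ and in Lemma 5.1. For these, split $\mathbb R^d$ into orthogonal irreducible subspaces. Each projection of $X$ solves an irreducible equation. In Lemma 5.1, the restriction of the radial function $\phi_*$ serves as its reference solution. By (3.1), the resulting bounds add up to the bound for $X$.
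- Lemma 6.1 is immediate, since $m(s)=\mathbb E\sum_j\|T_j\|^s$.

By Proposition 2.6(b), every $\Psi\in\mathcal H$ satisfies $\Psi(gx)=\|g\|^\alpha\Psi(x)$. Conversely, an exponent with this property is harmonic. It is $O(|x|^\alpha)$ because $\Gamma$ contains a similarity of norm strictly between $0$ and $1$. ∎
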